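\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\ta}{\mathfrak{t}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\git}{/\!\!/}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title{Abelian reductions of vertex algebras:\\
$C_2$-cofiniteness of logarithmic parafermions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a torus act on a simple, strongly finitely generated vertex operator
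superalgebra through currents that span a Lagrangian subspace of a Heisenberg
algebra. We prove that the BRST reduction is strongly finitely generated, and
that its associated variety is the Hamiltonian reduction of the original one, up
to a finite bijection. As a first application we prove the conjecture of Auger,
Creutzig and Ridout: the extended parafermion algebra of $L_k(\sll_2)$ is
$C_2$-cofinite at every negative admissible level. We obtain further
$C_2$-cofinite families from subregular $W$-algebras. We also prove the Higgs
branch conjecture for the boundary vertex algebras of abelian gauge theories,
with arbitrary charges.
\end{abstract}

\maketitle

\section{Introduction}

The best understood vertex algebra that is $C_2$-cofinite but not rational is
the triplet algebra $\mathcal W(p)$ \cite{AM}. It is an infinite extension of
the singlet algebra, which is not $C_2$-cofinite. For $p=2,3$ the singlet algebra
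is in turn the commutant of a Heisenberg algebra, in $L_{-1/2}(\sll_2)$ and in
$L_{-4/3}(\sll_2)$ respectively \cite{Rid,A1}. So in these cases two steps, a
coset followed by an extension, lead from an affine vertex algebra to a
$C_2$-cofinite one.

Auger, Creutzig and Ridout \cite{ACR} carried out the same two steps at every
negative admissible level $k=-2+p/q$, where $p,q\geq2$ are coprime and $p<2q$.
Decompose
$$L_k(\sll_2)=\bigoplus_{\lambda\in2\Z}C_\lambda\otimes M(1,\lambda)$$
under the Heisenberg subalgebra, and put
$$B_k=\bigoplus_{\lambda\in2(2q-p)\Z}C_\lambda .$$
Under an assumption on tensor categories, they showed that $B_k$ has finitely
many irreducible modules, and that their characters lie in a finite-dimensional
representation of the modular group. This led them to the following conjecture.

\begin{conjecture}[\cite{ACR}]\label{conj}
The algebra $B_k$ is $C_2$-cofinite for every negative admissible level $k$.
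\end{conjecture}

To our knowledge, this was known only at the few levels where $B_k$ can be
identified with a triplet or supertriplet algebra, or with an orbifold of one.

The algebra $B_k$ is a BRST reduction by a one-dimensional torus, and we shall
determine the associated variety $X_H$ of a general reduction $H$ of this kind.
The terms in the next statement are defined in Section \ref{sec2}.

\begin{theorem}\label{main}
Let $W$ be a simple, strongly finitely generated vertex operator superalgebra,
with weights in $\frac12\Z_{\geq0}$ and $W_0=\C\vac$. Let $\aaa\subset W_1$ span
a nondegenerate Heisenberg algebra. Let $\ta\subset\aaa$ be a Lagrangian subspace
whose zero modes integrate to a faithful action of a torus $T$, with moment map
$\mu:X_W\to\ta^*$. Let $H$ be the reduction of $W$ by $\ta$.
\begin{enumerate}
\item $H$ is strongly finitely generated.
\item The natural Poisson morphism $\pi:\mu^{-1}(0)\git T\to X_H$ is finite and
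bijective. It is an isomorphism if $\aaa$ vanishes on $\mu^{-1}(0)$.
\item $H$ is $C_2$-cofinite if and only if $\mu^{-1}(0)\git T$ is a point. If $W$
is quasi-lisse, then so is $H$.
\end{enumerate}
\end{theorem}

The morphism $\pi$ is not always an isomorphism (Remark \ref{notiso}). Our first
application settles Conjecture \ref{conj}.

\begin{theorem}\label{para}
For every negative admissible level $k$, the algebra $B_k$ is $C_2$-cofinite and
not rational.
\end{theorem}

In Section \ref{sec5} we also treat $L_k(\mathfrak g)$ for all simple
$\mathfrak g$, and the subregular $W$-algebras of type $A$.

The second application concerns the vertex algebras that Costello and Gaiotto
\cite{CG} attach to the boundary of a three-dimensional gauge theory. In analogy
with the conjecture of Beem and Rastelli \cite{BR}, their associated varieties
are expected to be Higgs branches; see \cite{BF}.

\begin{theorem}\label{gauge}
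Let $T\subset(\C^\times)^n$ be any subtorus, and let $H$ be the reduction by $T$
of $n$ $\beta\gamma$-systems and $n$ $bc$-systems with the same charges. Then $H$
is strongly finitely generated and quasi-lisse, and $X_H$ is isomorphic to the
Hamiltonian reduction of $T^*\C^n$ by $T$.
\end{theorem}

For a one-dimensional torus with unit charges this is due to Ferrari and Suter
\cite{FSu}. Kuwabara \cite{Ku} constructed closely related vertex algebras from
smooth hypertoric varieties. We also recall announcements by Arakawa, Ferrari and
M\"oller of a sheaf-theoretic treatment of the case where a smooth hypertoric
resolution exists. We have not consulted that work, and we claim Theorem
\ref{gauge} as new only beyond that case. Arakawa \cite{Ar2} showed that
associated varieties commute with BRST reduction under freeness hypotheses. No
such hypothesis is made here.

Our method comes from the proof by Adamovi\'c, Lin and Milas that cyclic
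orbifolds of $\mathcal W(p)$ are $C_2$-cofinite \cite[Lemma 3.3]{ALM}. They
project the product of two oppositely charged fields to a $C_2$-algebra. A free
field computation shows that the result is an exponential times a Laurent
polynomial, and the Morris identity shows that it is nonzero. Such a series is
not a Laurent polynomial, and this forces the required nilpotency.

We show that the same shape occurs in every simple algebra graded by a lattice. A
four-point identity replaces the free fields, and simplicity replaces the Morris
identity. Each point of $X_{W^T}$ thus acquires an exponent in $\ta$. The main
step is to prove that the exponent is the \emph{only} obstruction to lifting the
point to $X_W$. The exponent can always be removed by a transformation that the
reduction does not see, and Theorem \ref{main} follows.

Along the way we need $W^T$ to be strongly finitely generated, and we include a
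proof. Results of this type for free fields and at generic level are in
\cite{CL}. For finite groups, see Miyamoto \cite{Mi} and the recent work of
Riesen \cite{Rie}. We do not use these papers.

We have no result for nonabelian gauge groups. There the reduction is in general
not a quotient of a commutant, so the first step of our argument is missing.

\section{The reduced algebra $H$}\label{sec2}

We start by fixing notation. Parity is not assumed to be tied to conformal
weight. Vectors are homogeneous for all gradings in use, and $\pm$ denotes a sign
that plays no role. The translation operator is $\partial$. All varieties are
reduced.

Let $V$ be a $\frac12\Z_{\geq0}$-graded vertex superalgebra with $V_0=\C\vac$,
and let $R_V=V/C_2(V)$. The associated variety $X_V$ is the set of algebra
homomorphisms $R_V\to\C$. We regard such a homomorphism as a functional $\chi$ on
$V$ with $\chi(\vac)=1$ and
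\begin{equation}\label{char}
\chi(Y(u,s)v)=\chi(u)\chi(v)+(\text{negative powers of }s).
\end{equation}
In particular $\chi\circ\partial=0$. The algebra $V$ is strongly finitely
generated if and only if $R_V$ is finitely generated \cite{Li2}. In that case
$X_V$ is an affine Poisson variety, and $V$ is $C_2$-cofinite if and only if
$X_V$ is a point. One calls $V$ quasi-lisse if $X_V$ has finitely many symplectic
leaves \cite{AK}.

From now on $W$, $\aaa$, $\ta$ and $T$ are as in Theorem \ref{main}. Thus $\aaa$
is even, $A_{(0)}A'=0$ for $A,A'\in\aaa$, and the form
$A_{(1)}A'=\langle A,A'\rangle\vac$ is nondegenerate. Fix an isotropic complement
$\kk$ of $\ta$ in $\aaa$. The moment map is given by the images of $\ta$ in
$R_W$. Let $\Lambda\subset\ta^*$ be the character lattice of $T$, and write
$$W=\bigoplus_{\lambda\in\Lambda}W^\lambda,\qquad W^0=W^T.$$
We call $\lambda$ the charge. Since $W$ is simple, $Y(a,z)b\neq0$ for nonzero
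$a,b$, and $W$ is spanned by the vectors $a_{(n)}b$ for any fixed $b\neq0$
\cite[Section 4.5]{LL}. Hence all $W^\lambda$ are nonzero, and
\begin{equation}\label{simple}
\text{for }0\neq b\in W^{-\lambda}\text{ there are }a\in W^\lambda
\text{ and }n\in\Z\text{ with }a_{(n)}b=\vac .
\end{equation}

Let $\hat\aaa_-$ be the span of the modes $A_{(-n)}$ with $n\geq1$, and define
$\hat\ta_-$ and $\hat\kk_-$ in the same way. Set
$$Z=\{w\in W\mid J_{(n)}w=0\text{ for all }J\in\ta,\ n\geq0\},\qquad
H=Z/\hat\ta_-Z .$$
The subspace $\ta$ is central in $Z$, so $H$ is a vertex superalgebra. It is the
\emph{reduction} of $W$. Let $\Omega\subset W^0$ be the subspace killed by all
$A_{(n)}$ with $A\in\aaa$ and $n\geq1$. By the Stone--von Neumann theorem,
\begin{equation}\label{svn}
W^0=S(\hat\aaa_-)\otimes\Omega,\qquad Z=S(\hat\ta_-)\otimes\Omega,\qquad
H\cong\Omega .
\end{equation}
It follows that the relative BRST complex \cite{FGZ} is the tensor product of
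$\Omega$, a Koszul complex and a polynomial de Rham complex. So $H$ is the
relative BRST cohomology. It also follows that $R_{W^0}$ is generated by the
images of $Z$ and $\kk$.

Put $I=\hat\aaa_-W^0$ and let $\pr:W^0\to W^0/I\cong H$ be the projection. On $Z$
it is the quotient homomorphism.

\begin{lemma}\label{proj}
The map $\pr$ induces a surjective algebra homomorphism $R_{W^0}\to R_H$.
\end{lemma}

\begin{proof}
For $n\geq1$ let $D_n$ be the span of $I$ and of all $u_{(-n')}v$ with
$u,v\in\Omega$ and $n'\geq n$. We claim that $u_{(-n)}v\in D_n$ for all
$u,v\in W^0$, and that $u_{(-n)}v\in D_{n+1}$ if $u$ or $v$ lies in $I$.

Let $A\in\aaa$ and $m\geq1$. If $u\in\Omega$, then $A_{(0)}u\in\Omega$, and the
commutator formula gives
$$u_{(-n)}A_{(-m)}v\equiv-(A_{(0)}u)_{(-n-m)}v\pmod I .$$
This proves the claim for $u\in\Omega$, by induction on $\wt v$. For arbitrary
$u$, the iterate formula gives
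$$(A_{(-m)}u)_{(-n)}v\equiv\sum_{j\geq0}c_j\,u_{(-n-m-j)}A_{(j)}v\pmod I$$
with scalars $c_j$. The claim follows by induction on $\wt u$.

Since $\pr(D_2)\subset C_2(H)$, we get $\pr(C_2(W^0))\subset C_2(H)$ and
$\pr(u_{(-1)}v)\equiv\pr(u)_{(-1)}\pr(v)$ modulo $C_2(H)$.
\end{proof}

Fix finitely many homogeneous strong generators of $W$, of positive weight. A
\emph{monomial} is a vector $a^1_{(-n_1)}\cdots a^r_{(-n_r)}\vac$, where the
$a^j$ are generators and $n_j\geq1$. Its \emph{type} is the multiset
$\{a^1,\dots,a^r\}$, and its \emph{height} is $\sum\wt a^j$. Let
$\mathcal G_\ell$ be the span of the monomials of height at most $\ell$. This is
Li's standard filtration: the $(-1)$-st product makes its associated graded space
a supercommutative algebra \cite{Li1}.

A type is \emph{neutral} if its total charge is zero. It is \emph{minimal} if it
is minimal among the nonempty neutral types. It is \emph{free} if it contains no
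nonempty neutral type.

\begin{lemma}\label{mono}
\begin{enumerate}
\item There are finitely many minimal types, and the monomials of minimal type
strongly generate $W^0$.
\item $W^\lambda$ is spanned by monomials of free type and by vectors
$u_{(-1)}a$, where $u\in W^0$ has positive weight and $a\in W^\lambda$.
\item For each $\lambda$ there is $C$ such that every free type of charge
$n\lambda$, $n\geq1$, has at most $Cn$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
The finiteness in (1) is Dickson's lemma. A monomial whose type is not free
equals $\pm u_{(-1)}a$ modulo lower height, where $u$ is a monomial of minimal
type and $a$ is a monomial. Induction on the height gives (2), with $u$ of this
form. The only free neutral type is empty, so (1) follows by induction on the
weight.

For (3), adjoin a formal generator of charge $-\lambda$. Add $n$ copies of it to
a free type of charge $n\lambda$. The result is a disjoint union of minimal types
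for the enlarged set of generators. Each of them contains a copy of the formal
generator, so there are at most $n$. Their sizes are bounded by Dickson's lemma.
\end{proof}

\section{The algebra $W^T$}

Let $R$ be a supercommutative algebra and let $\chi:R_{W^0}\to R$ be an even
homomorphism. Then \eqref{char} holds for $u,v\in W^0$. Let $a_1,\dots,a_n\in W$
have total charge zero. In each argument below, $N$ is an even integer that
exceeds the orders of locality of the finitely many fields involved. Put
$$G_{a_1,\dots,a_n}(z_1,\dots,z_n)=\prod_{i<j}(z_i-z_j)^N\,
\chi\bigl(Y(a_1,z_1)\cdots Y(a_n,z_n)\vac\bigr)\in R[[z_1,\dots,z_n]].$$
Up to sign, this series is unchanged by permutations of the pairs $(a_i,z_i)$. It
is translation invariant, because $\chi\circ\partial=0$. For $n=2$ we have
$G_{a,b}(z_1,z_2)=F_{a,b}(z_1-z_2)$, where
$$F_{a,b}(x)=x^Nf_{a,b}(x),\qquad f_{a,b}(x)=\chi(Y(a,x)b).$$

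\begin{lemma}\label{cluster}
Let $S$ be a nonempty proper subset of $\{1,\dots,n\}$ such that the $a_i$,
$i\in S$, have total charge zero. Put $\partial_S=\sum_{i\in S}\partial_{z_i}$
and $M=N|S|(n-|S|)$. Then $G=G_{a_1,\dots,a_n}$ satisfies
$$\partial_S^{M+1}G=0,\qquad\partial_S^MG=\pm M!\,G_S\,G_{S^c},$$
where $G_S$ and $G_{S^c}$ are the series attached to the two subfamilies.
\end{lemma}

\begin{proof}
We may take $S=\{1,\dots,r\}$. Let
$$A=\prod_{i<j\leq r}(z_i-z_j)^N\,Y(a_1,z_1)\cdots Y(a_r,z_r)\vac
\in W^0[[z_1,\dots,z_r]],$$
and define $B\in W^0[[z_{r+1},\dots,z_n]]$ in the same way from the other
vectors. By associativity \cite[Section 4.5]{FB},
$$G(z_1+s,\dots,z_r+s,z_{r+1},\dots,z_n)
=\prod_{i\leq r<j}(s+z_i-z_j)^N\,\chi(Y(A,s)B)$$
in $R((s))[[z_1,\dots,z_n]]$. By \eqref{char}, the right side contains no power
of $s$ above $s^M$, and the coefficient of $s^M$ is $\chi(A)\chi(B)$. Now apply
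Taylor's formula to the left side.
\end{proof}

The next identity takes the place of the free field computation in \cite{ALM}.

\begin{lemma}\label{ode}
Suppose that $a_i\in W^\lambda$, and let $a\in W^\lambda$, $b\in W^{-\lambda}$.
With $M=2nN$,
\begin{equation}\label{lc}
(\partial_{z_i}-\partial_x)^{M+1}
\bigl(G_{a_1,\dots,a_n}(z_1,\dots,z_n)\,F_{a,b}(x)\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider $\widetilde G=G_{a_1,\dots,a_n,a,b}(z_1,\dots,z_n,y_1,y_2)$. Both pairs
$\{a_i,b\}$ and $\{a,b\}$ are neutral. By Lemma \ref{cluster},
$(\partial_{z_i}+\partial_{y_2})^{M+1}$ kills $\widetilde G$, and
$$(\partial_{y_1}+\partial_{y_2})^M\widetilde G
=\pm M!\,G_{a_1,\dots,a_n}F_{a,b}(y_1-y_2).$$
The two operators commute. Put $x=y_1-y_2$.
\end{proof}

\begin{proposition}\label{fg}
The algebra $R_{W^0}$ is finitely generated.
\end{proposition}

\begin{proof}
Let $\mathfrak m$ be the ideal of elements of positive weight in $R_{W^0}$. Take
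$R=R_{W^0}/\mathfrak m^2$, with $\chi$ the quotient map. By Lemma \ref{mono}(1)
it is enough to show that $\chi$ kills all monomials of a given minimal type and
of large weight.

List the type in any order as $a_1,\dots,a_n$, and put $G=G_{a_1,\dots,a_n}$.
Write $G^{(m)}$ for the part of $G$ whose coefficients have weight $m$. It is a
homogeneous polynomial of degree $m+N\binom n2-\sum\wt a_j$.

Fix $i$. By \eqref{simple} we can choose $a,b$ as in Lemma \ref{ode} so that
$F=F_{a,b}$ has $F^{(0)}=cx^e$ with $c\in\C^\times$. Then $F^{(m)}$ is a multiple
of $x^{e+m}$. For $m>0$, the weight $m$ part of \eqref{lc} reads
$$(\partial_{z_i}-\partial_x)^{M+1}\bigl(G^{(m)}F^{(0)}+G^{(0)}F^{(m)}\bigr)=0 .$$
Apply $\partial_x^e$ and set $x=0$. If $m>M+1$, the second term contributes
nothing, and we get $\partial_{z_i}^{M+1}G^{(m)}=0$. This holds for all $i$, so
the degree of a nonzero $G^{(m)}$ is bounded. Hence $G^{(m)}=0$ for large $m$.
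Therefore $\chi$ kills all coefficients of
$Y(a_1,z_1)\cdots Y(a_n,z_n)\vac$ of large weight, as required.
\end{proof}

From now on $R=\C$. For $J\in\ta$ and $a\in W^\lambda$, the commutator formula
gives
\begin{equation}\label{shift}
e^{J_{(1)}}Y(a,z)e^{-J_{(1)}}=e^{\lambda(J)z}\,Y(e^{J_{(1)}}a,z).
\end{equation}
So $e^{J_{(1)}}$ is an automorphism of the vertex superalgebra $W^0$. It fixes
$Z$ pointwise, and sends $K\in\kk$ to $K+\langle J,K\rangle\vac$. For
$\chi\in X_{W^0}$ we write $\chi^J=\chi\circ e^{J_{(1)}}\in X_{W^0}$.

\begin{proposition}\label{expo}
For each $\chi\in X_{W^0}$ there is a unique $\phi_\chi\in\ta$ such that
$$G_{a_1,\dots,a_n}\in e^{\sum_i\lambda_i(\phi_\chi)z_i}\,\C[z_1,\dots,z_n]$$
whenever $a_i\in W^{\lambda_i}$ and $\sum\lambda_i=0$. Moreover
$\phi_{\chi^J}=\phi_\chi+J$.
\end{proposition}

\begin{proof}
Fix $\lambda$. By \eqref{simple} there are $a\in W^\lambda$ and
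$b\in W^{-\lambda}$ with $F=F_{a,b}\neq0$. Lemma \ref{ode} gives
$$(\partial_z-\partial_x)^{M+1}\bigl(F(z)F(x)\bigr)=0 .$$
Take the coefficient of a power of $x$ that occurs in $F(x)$. This is a nonzero
linear differential equation for $F(z)$ with constant coefficients. So $F$ is a
finite sum of polynomials times exponentials. The operator
$\partial_z-\partial_x$ is injective on $\C[z,x]e^{\alpha z+\beta x}$ for
$\alpha\neq\beta$, so only one exponential occurs. Thus
$F(x)=P(x)e^{\phi(\lambda)x}$, with $P$ a nonzero polynomial and
$\phi(\lambda)\in\C$.

Now let $G=G_{a_1,\dots,a_n}$ with $a_i\in W^\lambda$. Equation \eqref{lc}
becomes
$$(\partial_{z_i}-\phi(\lambda)-\partial_x)^{M+1}(G\,P(x))=0 .$$
The top coefficient in $x$ gives $(\partial_{z_i}-\phi(\lambda))^{M+1}G=0$. Hence
$e^{-\sum\phi(\lambda_i)z_i}G$ is a polynomial. If $G\neq0$, translation
invariance forces $\sum\phi(\lambda_i)=0$.

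By \eqref{simple}, and because $Y(a,z)a'\neq0$ for nonzero $a,a'$, there are
nonzero series $G$ with charges $(-\lambda,\lambda)$ and
$(-\lambda-\lambda',\lambda,\lambda')$. So $\phi$ is additive, and defines an
element $\phi_\chi$ of $\operatorname{Hom}(\Lambda,\C)=\ta$. It is unique because
$F\neq0$. The last statement follows from \eqref{shift}.
\end{proof}

We call $\phi_\chi$ the \emph{exponent} of $\chi$. In particular $f_{a,b}(x)$ is
$e^{\lambda(\phi_\chi)x}$ times a Laurent polynomial.

\section{The associated variety of $H$}

We have $R_W^T=W^0/(W^0\cap C_2(W))$, so $X_W\git T$ is a closed subvariety of
$X_{W^0}$. It consists of the $\chi$ for which no $f_{a,b}$ contains a positive
power of the variable. Such a point has exponent zero, since a nonzero Laurent
polynomial times a nonconstant exponential is not a Laurent polynomial. We prove
the converse.

\begin{proposition}\label{lift}
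If $\phi_\chi=0$, then $\chi\in X_W\git T$.
\end{proposition}

Fix $\chi$ with $\phi_\chi=0$, and extend it by zero to the $W^\lambda$ with
$\lambda\neq0$. Then $\chi(Y(a_1,z_1)\cdots Y(a_n,z_n)\vac)$ is the expansion, in
$|z_1|>\dots>|z_n|$, of the translation invariant rational function
$$\langle a_1(z_1)\cdots a_n(z_n)\rangle
=G_{a_1,\dots,a_n}\Big/\prod_{i<j}(z_i-z_j)^N .$$
The degree of a rational function, in one variable or in all of them, is the
degree of its numerator minus that of its denominator. Each $f_{a,b}$ is a
Laurent polynomial. Set
$$\nu(\lambda)=\sup\{\deg f_{a,b}\mid a\in W^\lambda,\ b\in W^{-\lambda}\}.$$
We must show that $\nu(\lambda)\leq0$. We shall see that $\nu(n\lambda)$ grows at
most linearly in $n$, whereas a positive value would force quadratic growth.

Skew-symmetry gives $f_{a,b}(z)=\pm f_{b,a}(-z)$, so $\nu(-\lambda)=\nu(\lambda)$.
Moving $a_i$ to the left shows that $\langle a_1(z_1)\cdots a_n(z_n)\rangle$ has
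degree at most $\nu(\lambda_i)$ in $z_i$. For $u\in W^0$ and $m\geq1$, the
commutator formula and \eqref{char} give
\begin{equation}\label{move}
f_{a,u_{(-m)}b}(z)=\delta_{m,1}\,\chi(u)f_{a,b}(z)
\pm\sum_{j\geq0}\binom{-m}{j}z^{-m-j}f_{u_{(j)}a,b}(z).
\end{equation}

\begin{lemma}\label{linear}
Each $\nu(\lambda)$ is finite, and for each $\lambda$ there is $C'$ with
$\nu(n\lambda)\leq C'n$ for all $n\geq1$.
\end{lemma}

\begin{proof}
Use Lemma \ref{mono}(2), formula \eqref{move}, skew-symmetry and induction on
$\wt a+\wt b$. They show that $\nu(\lambda)$ is the supremum over pairs $a,b$ of
monomials of free type. By Lemma \ref{mono}(3) only finitely many types occur.
For given ordered types $(a_i)$ and $(b_j)$, each $f_{a,b}(s)$ is a coefficient
in the expansion for large $s$ of the single rational function
$$\langle a_1(s+z_1)\cdots a_r(s+z_r)\,b_1(w_1)\cdots b_{r'}(w_{r'})\rangle .$$
So its degree is bounded, and $\nu(\lambda)$ is finite.

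Choose $\sigma\geq0$ with $\nu(\lambda')\leq\sigma\wt a$ for every generator $a$,
where $\lambda'$ is the charge of $a$. Write $a_{[m]}=a_{(-m-1)}$ for the
coefficient of $z^m$ in $Y(a,z)$. We claim that
\begin{equation}\label{slope}
\chi\bigl(a^1_{[m_1]}\cdots a^r_{[m_r]}W\bigr)=0
\quad\text{if }a^j\in\mathcal G_{\ell_j}\text{ and }
\textstyle\sum m_j>\sigma\sum\ell_j .
\end{equation}
The proof is a reordering argument of the kind used in \cite{GN}, by induction on
$\sum\ell_j$. Expanding derivatives and normally ordered products does not
increase $\sum\ell_j$ and does not decrease $\sum m_j$. So we may assume that
$a^j$ is a generator of weight $\ell_j$. Then $m_j>\sigma\ell_j$ for some $j$.
Move that factor to the far left, where $\chi$ kills the product. For generators
$a,a'$, the supercommutator $[a_{[m]},a'_{[m']}]$ is a combination of the modes
$(a_{(i)}a')_{[m+m'+i+1]}$ with $i\geq0$, and
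$a_{(i)}a'\in\mathcal G_{\wt a+\wt a'-1}$. So the commutator terms vanish by
induction. This proves \eqref{slope}.

In particular $\deg f_{a,b}\leq\sigma\ell$ for $a\in\mathcal G_\ell$. By Lemma
\ref{mono}(3), the height of a monomial of free type and charge $n\lambda$ is at
most a constant times $n$.
\end{proof}

\begin{lemma}\label{three}
Let $g\neq0$ be a translation invariant rational function of $z_1,z_2,z_3$ with
poles only on the diagonals. If $g$ has total degree $d$ and degree $d_i$ in
$z_i$, then $d_1+d_2+d_3\geq2d$.
\end{lemma}

\begin{proof}
Multiplication by $z_i-z_j$ raises both sides by $2$, so we may assume that $g$
is a polynomial. Passing to its top homogeneous part does not increase the $d_i$.
Then $g$ is a binary form of degree $d$ in the differences of the variables. Its
order of vanishing along $z_2=z_3$ is $d-d_1$, and similarly for the other two
diagonals. The three orders add up to at most $d$.
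\end{proof}

\begin{lemma}\label{double}
We have $\nu(2\lambda)\geq4\nu(\lambda)$.
\end{lemma}

\begin{proof}
Put $\nu=\nu(\lambda)$. Choose $a\in W^\lambda$ and $b\in W^{-\lambda}$ with
$\deg f_{a,b}=\nu$. For $c\in W^{-\lambda}$, let $\psi(c)$ be the coefficient of
$z^\nu$ in $f_{a,c}(z)$. Thus $\psi(b)\neq0$. Since $f_{a,\partial c}=-f'_{a,c}$,
we have $\psi\circ\partial=0$. By \eqref{move} and the maximality of $\nu$,
\begin{equation}\label{whit}
\psi(Y(u,w)c)=\chi(u)\psi(c)+(\text{negative powers of }w)\qquad(u\in W^0).
\end{equation}
By skew-symmetry, $\psi(Y(c,w)u)$ also contains no positive power of $w$.

Let $g(z_1,z_2,z_3)$ be the coefficient of $z^\nu$ in the expansion of
$\langle a(z)a(z_1)b(z_2)b(z_3)\rangle$ at $z=\infty$. It is a rational function
with poles only on the diagonals, and it expands to
$$\psi\bigl(Y(a,z_1)Y(b,z_2)Y(b,z_3)\vac\bigr).$$
It is translation invariant because $\psi\circ\partial=0$. Moving either copy of
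$b$ to the left shows that $g$ has degree at most $0$ in $z_2$ and in $z_3$. By
associativity and \eqref{whit}, the expansion of $g(w+x,w,0)$ in $|w|>|x|$ is
$$\psi\bigl(Y(Y(a,x)b,w)b\bigr)=\psi(b)f_{a,b}(x)+(\text{negative powers of }w).$$
So $g\neq0$, and its total degree is at least $\nu$. By Lemma \ref{three}, its
degree in $z_1$ is at least $2\nu$. Hence there is $c\in W^{-2\lambda}$ such that
$\psi(Y(a,z_1)c)$ has degree at least $2\nu$.

Now consider $\langle a(z)a(z_1)c(z_0)\rangle$. At $z_0=0$, the coefficient of
$z^\nu$ in its expansion is $\psi(Y(a,z_1)c)$. So its total degree is at least
$3\nu$. Its degrees in the three variables are at most $\nu$, $\nu$ and
$\nu(2\lambda)$. Lemma \ref{three} gives $2\nu+\nu(2\lambda)\geq6\nu$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
By Lemmas \ref{linear} and \ref{double},
$4^r\nu(\lambda)\leq\nu(2^r\lambda)\leq C'2^r$ for all $r\geq0$. Hence
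$\nu(\lambda)\leq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Lemma \ref{proj} and Proposition \ref{fg}.

Put $Q=\mu^{-1}(0)\git T$. By Proposition \ref{lift},
$$Q=\{\chi\in X_{W^0}\mid\chi(\ta)=0,\ \phi_\chi=0\}.$$
The inclusion $Z\subset W$ induces a graded Poisson homomorphism
$R_H=R_Z/(\ta)\to R_W^T/(\ta)$. This defines $\pi$, which is restriction to $Z$.

Let $\xi\in X_H$. By Lemma \ref{proj}, $\chi=\xi\circ\pr$ is a point of
$X_{W^0}$. It kills $\ta$ and restricts to $\xi$. For $J=-\phi_\chi$, the point
$\chi^J$ has the same restriction to $Z$ and has exponent zero. So $\pi$ is
surjective.

Suppose that $\chi,\chi'\in Q$ agree on $Z$. Choose $J\in\ta$ with
$\chi'(K)=\chi(K)+\langle J,K\rangle$ for all $K\in\kk$. Since $Z$ and $\kk$
generate $R_{W^0}$, we have $\chi'=\chi^J$. Comparing exponents gives $J=0$. So
$\pi$ is injective. In particular the fiber over the origin is one point, and
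$\pi$ is finite by the graded Nakayama lemma.

The ring $\C[Q]$ is generated by the images of $R_H$ and $\kk$. If $\aaa$
vanishes on $\mu^{-1}(0)$, then $\pi$ is a surjective closed embedding, hence an
isomorphism. This proves (2). The first claim of (3) follows from (1) and (2).
The second is proved in the Appendix.
\end{proof}

\begin{corollary}\label{tensor}
Let $V$ and $U$ be simple, strongly finitely generated vertex operator
superalgebras, graded as $W$ is, with $U$ $C_2$-cofinite. Let a torus $T$ act on
both through Heisenberg currents $h\in V_1$ and $h'\in U_1$ of opposite
nondegenerate levels. Let $H$ be the reduction of $V\otimes U$ by the currents
$h+h'$. Then $H$ is strongly finitely generated, and
$X_H\cong\mu_V^{-1}(0)\git T$, where $\mu_V$ is the moment map of $X_V$. If $V$
is quasi-lisse, then so is $H$.
\end{corollary}

\begin{proof}
The kernel of the action is finite, and we divide by it. The currents $h+h'$ form
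a Lagrangian subspace of the span $\aaa$ of all $h$ and $h'$. We have
$X_{V\otimes U}=X_V$, and the $h'$ vanish on it. So $\mu=\mu_V$, and $\aaa$
vanishes on $\mu^{-1}(0)$.
\end{proof}

\begin{remark}\label{notiso}
Let $W$ be the tensor product of $L_{1/2}(\sll_2)$ and one $\beta\gamma$-system.
The Cartan current $h$ has level $1$, and the $\beta\gamma$ current $j$ has level
$-1$. Take $\ta=\C(h+j)$. The weight one part of $W^0$ is spanned by $h$ and $j$,
so $H_1=0$. But $X_W=\mathcal N\times\C^2$, where $\mathcal N$ is the nilpotent
cone, and $h$ is a nonzero invariant of weight one on $\mu^{-1}(0)$. So $\pi$ is
not an isomorphism.
\end{remark}

\section{Logarithmic parafermions}\label{sec5}

Let $V$ be as in Corollary \ref{tensor}. Let $\hh\subset V_1$ span a
nondegenerate Heisenberg algebra that integrates to a torus $T$ with character
lattice $\Lambda$. Write
$$V=\bigoplus_{\lambda\in\Lambda}C_\lambda\otimes M(1,\lambda),$$
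where $M(1,\lambda)$ is the Fock module. The products of $V$ factor as
intertwining operators $\mathcal Y$ among the $C_\lambda$, times the standard
ones among Fock modules \cite{CKLR}. Let $L\subset\Lambda$ be a sublattice of
finite index that is even and negative definite for the induced form on $\hh^*$.
The \emph{extended parafermion algebra} is
$$B_L=\bigoplus_{\lambda\in L}C_\lambda ,$$
with products given by $\mathcal Y$ and the usual sign cocycle of $L$.

\begin{theorem}\label{BL}
The algebra $B_L$ is strongly finitely generated, and
$X_{B_L}\cong\mu_V^{-1}(0)\git T$. If $V$ is quasi-lisse, then so is $B_L$.
\end{theorem}

\begin{proof}
Let $L'$ be $L$ with the opposite form, and let $U=V_{L'}$ be its lattice vertex
algebra, which is $C_2$-cofinite. For $h\in\hh$ let $h'\in U_1$ be the current
that acts on $e^\lambda$ by $\lambda(h)$. The levels are opposite. In the
reduction of $V\otimes U$ we have
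$$\Omega=\bigoplus_{\lambda\in L}C_\lambda\otimes e^\lambda\otimes e^{-\lambda}.$$
In the product of two such vectors, the factors $z^{(\lambda,\lambda')}$ from the
Fock modules of $V$ cancel those from $U$. The two exponentials of creation
operators combine to an exponential in $\hat\ta_-$, which becomes $1$ in $H$.
What remains is $\mathcal Y$ times the cocycle. So $H=B_L$, and Corollary
\ref{tensor} applies.
\end{proof}

We use the following results of Arakawa \cite{Ar1}. At an admissible level $k$,
the variety $X_{L_k(\mathfrak g)}$ is the closure of a nilpotent orbit
$\mathbb O_k$. If $f\in\overline{\mathbb O}_k$, the associated variety of the
simple $W$-algebra $\mathcal W_k(\mathfrak g,f)$ lies in the intersection of
$\overline{\mathbb O}_k$ with the Slodowy slice at $f$. For $\sll_n$, the orbit
is regular when the denominator of $k$ is at least $n$.

\begin{proof}[Proof of Theorem \ref{para}]
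Let $V=L_k(\sll_2)$ and $L=2(2q-p)\Z=2kq\Z$. The form is
$(\lambda,\lambda')=\lambda\lambda'/2k$, so a generator of $L$ has norm
$-2q(2q-p)$. Thus $L$ is even and negative definite, and $B_k=B_L$. The
$T$-invariant functions on $X_V=\{h^2+4ef=0\}$ are the polynomials in $h$, and
$\mu_V=h$. So $\mu_V^{-1}(0)\git T$ is a point. By Theorem \ref{BL}, $B_k$ is
$C_2$-cofinite.

For irrationality we use the modules considered in \cite{ACR}. By \cite{A2,KR}
there is a nonsplit extension $0\to D\to E\to D'\to0$ of $\Z_{\geq0}$-graded
$V$-modules, with $D$ and $D'$ irreducible, on which $h_{(0)}$ is semisimple with
eigenvalues in $\gamma+2\Z$ for some $\gamma\in\frac1q\Z$. Write
$E=\bigoplus E_\lambda\otimes M(1,\lambda)$, and similarly for $D$ and $D'$.
Since $V$ is simple, $D_\gamma$ and $D'_\gamma$ are nonzero.

As $(\gamma,L)\subset\Z$, we can reduce $E\otimes V_{L'-\gamma}$. This gives a
$\Z_{\geq0}$-graded $B_k$-module $\bigoplus_{\lambda\in\gamma+L}E_\lambda$, with
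submodule $\bigoplus_{\lambda\in\gamma+L}D_\lambda$. If $B_k$ were rational, this
submodule would be a direct summand. Then $E_\gamma=D_\gamma\oplus P$ as
$C_0$-modules, with $P\neq0$. The $V$-submodule generated by
$P\otimes M(1,\gamma)$ has exactly this space as its part of charge $\gamma$. So
it neither contains $D$ nor lies in $D$. It is therefore a complement to $D$,
which is a contradiction.
\end{proof}

\begin{corollary}
Let $k$ be admissible, and let $L$ be any even sublattice of finite index.
\begin{enumerate}
\item Let $V=L_k(\mathfrak g)$ with $k<0$, and let $\hh$ be a Cartan subalgebra.
Then $B_L$ is quasi-lisse, and
$X_{B_L}\cong(\overline{\mathbb O}_k\cap\hh^\perp)\git T$.
\item Let $V=\mathcal W_k(\sll_n,f_{\rm sub})$ with $n\geq3$ and $k=-n+p/q$ in
lowest terms. Suppose that $q\geq n$ and $p/q<n/(n-1)$. Then $B_L$ is
$C_2$-cofinite.
\end{enumerate}
\end{corollary}

\begin{proof}
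Part (1) is Theorem \ref{BL}. In (2) we use the Dynkin grading. The algebra has a
Heisenberg current with integral charges and level $\frac{n-1}{n}(k+n)-1<0$
\cite{FS}. The variety $X_V$ lies in the Kleinian surface $xy=z^n$. Here $z$ is
a multiple of the current, and $x,y$ have charges $\pm1$. The invariants are the
polynomials in $z$, so the Hamiltonian reduction is a point.
\end{proof}

\section{Abelian gauge theories}

\begin{proof}[Proof of Theorem \ref{gauge}]
Let $V$ be the tensor product of the $\beta\gamma$-systems and $U$ that of the
$bc$-systems, with all generators of weight $\frac12$. Both are simple. The
variety $X_V=T^*\C^n$ is symplectic, and $U$ is $C_2$-cofinite. Let
$\rho_1,\dots,\rho_n$ be the weights of $T$ on $\C^n$. The levels on $V$ and $U$
are $-\sum\rho_i\otimes\rho_i$ and $\sum\rho_i\otimes\rho_i$. These are
nondegenerate, since the $\rho_i$ are integral and span $\ta^*$. Now apply
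Corollary \ref{tensor}.
\end{proof}

The proof does not need the charges to be unimodular. It also applies when the
$bc$-systems are replaced by any other algebra $U$ as in Corollary \ref{tensor}
that cancels the level.

\section{Appendix: Symplectic leaves}

Suppose that $X_W$ has finitely many symplectic leaves. They are then smooth,
locally closed subvarieties \cite{BG}. They are stable under $T$, since the
action is Hamiltonian. We prove that $X_H$ has finitely many leaves. The first
step is the standard stratification of a Hamiltonian reduction by stabilizers.

\begin{lemma}\label{leaves}
Every irreducible closed Poisson subvariety $Y$ of $Q=\mu^{-1}(0)\git T$ is
generically symplectic.
\end{lemma}

\begin{proof}
Every point of $Q$ is the image of a closed orbit. The points with closed orbit
form a constructible set, and only finitely many stabilizers occur. So there is a
smooth locally closed $\Sigma\subset\mu^{-1}(0)$ that dominates $Y$, lies in one
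leaf $S$, and consists of points with closed orbit and with one stabilizer $A$.

Let $x\in\Sigma$ have orbit $O$. The ideal of $O$ maps onto the sections of the
conormal bundle of $O$, and taking $T$-invariants is exact. So the differentials
at $x$ of invariant functions span the $A$-invariant covectors that kill $T_xO$.
Their Hamiltonian vectors therefore span
$$(T_xS)^A\cap(T_xO)^\perp=(T_xS)^A\cap\ker d\mu\ \supset\ T_x\Sigma .$$
For general $x$, the space $T_x\Sigma$ maps onto the tangent space of $Y$. Hence
that tangent space is spanned by Hamiltonian vectors.
\end{proof}

For $K\in\kk$, the operator $K_{(0)}$ preserves $Z$ and induces a Poisson
derivation of $\C[X_H]$. Under $\pi$ it corresponds to $\{K,\cdot\}$. Call a
closed subvariety of $X_H$ \emph{stable} if its ideal is preserved by these
derivations and by all Hamiltonian ones. In characteristic zero, a derivation
that preserves an ideal also preserves its radical and its minimal primes. So the
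irreducible components of a stable subvariety are stable.

Let $Y\subset X_H$ be stable and irreducible. Since $\pi$ is a homeomorphism,
$\pi^{-1}(Y)$ is irreducible. It is a Poisson subvariety, because $R_H$ and $\kk$
generate $\C[Q]$. By Lemma \ref{leaves} it is generically symplectic. The Poisson
morphism $\pi^{-1}(Y)\to Y$ is finite and bijective, hence birational. So the
smooth symplectic locus of $Y$ is nonempty, and it is a single leaf. Its
complement in $Y$ is preserved by all Poisson derivations of $\C[Y]$, so it is
again stable. By induction on the dimension, $X_H$ has finitely many leaves. This
completes the proof of Theorem \ref{main}.

\begin{thebibliography}{CKLR}

\bibitem[A1]{A1} D. Adamovi\'c, A construction of admissible $A_1^{(1)}$-modules
of level $-\frac43$, J. Pure Appl. Algebra 196 (2005).

\bibitem[A2]{A2} D. Adamovi\'c, Realizations of simple affine vertex algebras and
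their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$, Comm. Math.
Phys. 366 (2019).

\bibitem[ALM]{ALM} D. Adamovi\'c, X. Lin and A. Milas, ADE subalgebras of the
triplet vertex algebra $\mathcal W(p)$: $A$-series, Commun. Contemp. Math. 15
(2013).

\bibitem[AM]{AM} D. Adamovi\'c and A. Milas, On the triplet vertex algebra
$\mathcal W(p)$, Adv. Math. 217 (2008).

\bibitem[Ar1]{Ar1} T. Arakawa, Associated varieties of modules over Kac--Moody
algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015).

\bibitem[Ar2]{Ar2} T. Arakawa, Chiral algebras of class $\mathcal S$ and
Moore--Tachikawa varieties, arXiv:1811.01577.

\bibitem[AK]{AK} T. Arakawa and K. Kawasetsu, Quasi-lisse vertex algebras and
modular linear differential equations, Progr. Math. 326 (2018).

\bibitem[ACR]{ACR} J. Auger, T. Creutzig and D. Ridout, Modularity of logarithmic
parafermion vertex algebras, Lett. Math. Phys. 108 (2018).

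\bibitem[BF]{BF} C. Beem and A. E. V. Ferrari, Free field realisation of boundary
vertex algebras for Abelian gauge theories in three dimensions, preprint (2023).

\bibitem[BR]{BR} C. Beem and L. Rastelli, Vertex operator algebras, Higgs
branches, and modular differential equations, J. High Energy Phys. (2018).

\bibitem[BG]{BG} K. A. Brown and I. Gordon, Poisson orders, symplectic reflection
algebras and representation theory, J. Reine Angew. Math. 559 (2003).

\bibitem[CG]{CG} K. Costello and D. Gaiotto, Vertex operator algebras and 3d
$\mathcal N=4$ gauge theories, J. High Energy Phys. (2019).

\bibitem[CKLR]{CKLR} T. Creutzig, S. Kanade, A. R. Linshaw and D. Ridout,
Schur--Weyl duality for Heisenberg cosets, Transform. Groups 24 (2019).

\bibitem[CL]{CL} T. Creutzig and A. R. Linshaw, Cosets of affine vertex algebras
inside larger structures, J. Algebra 517 (2019).

\bibitem[FS]{FS} B. L. Feigin and A. M. Semikhatov, $W_n^{(2)}$ algebras, Nuclear
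Phys. B 698 (2004).

\bibitem[FSu]{FSu} A. E. V. Ferrari and A. Suter, $L_1(\mathfrak{psl}_{n|n})$
from BRST reductions, associated varieties and nilpotent orbits, preprint (2024).

\bibitem[FB]{FB} E. Frenkel and D. Ben-Zvi, \emph{Vertex Algebras and Algebraic
Curves}, 2nd ed., Amer. Math. Soc., 2004.

\bibitem[FGZ]{FGZ} I. B. Frenkel, H. Garland and G. J. Zuckerman, Semi-infinite
cohomology and string theory, Proc. Natl. Acad. Sci. USA 83 (1986).

\bibitem[GN]{GN} M. R. Gaberdiel and A. Neitzke, Rationality, quasirationality
and finite $W$-algebras, Comm. Math. Phys. 238 (2003).

\bibitem[KR]{KR} K. Kawasetsu and D. Ridout, Relaxed highest-weight modules I:
rank 1 cases, Comm. Math. Phys. 368 (2019).

\bibitem[Ku]{Ku} T. Kuwabara, Vertex algebras associated with hypertoric
varieties, Int. Math. Res. Not. (2021).

\bibitem[LL]{LL} J. Lepowsky and H. Li, \emph{Introduction to Vertex Operator
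Algebras and Their Representations}, Birkh\"auser, 2004.

\bibitem[Li1]{Li1} H. Li, Vertex algebras and vertex Poisson algebras, Commun.
Contemp. Math. 6 (2004).

\bibitem[Li2]{Li2} H. Li, Abelianizing vertex algebras, Comm. Math. Phys. 259
(2005).

\bibitem[Mi]{Mi} M. Miyamoto, $C_2$-cofiniteness of cyclic-orbifold models, Comm.
Math. Phys. 335 (2015).

\bibitem[Rid]{Rid} D. Ridout, $\widehat{\mathfrak{sl}}(2)_{-1/2}$ and the triplet
model, Nuclear Phys. B 835 (2010).

\bibitem[Rie]{Rie} A. Riesen, Associated varieties of finite-group orbifolds,
arXiv:2611.03611.

\end{thebibliography}

\end{document}
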